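\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\step}[1]{\smallskip\noindent\textbf{#1}}

\begin{document}

\title{On the existence of super edge-magic labelings of trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In 1970, Kotzig and Rosa asked whether every tree is edge-magic. In 1998, Enomoto, Llad\'o, Nakamigawa, and Ringel made the stronger conjecture that every $n$-vertex tree is \emph{super edge-magic}: its vertices can be numbered $1,\dots,n$ so that the sums along its edges are $n-1$ consecutive integers. This would also imply the 1980 conjecture of Graham and Sloane that every tree is harmonious. We prove all three statements for every tree with sufficiently many non-leaf vertices, with no restriction on the degrees.
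\end{abstract}

\maketitle

\section{Introduction}

An \emph{edge-magic labeling} of an $n$-vertex tree $T$ is a bijection $f:V(T)\cup E(T)\to\{1,\dots,2n-1\}$ for which $f(u)+f(v)+f(uv)$ is the same for every edge $uv$. It is \emph{super edge-magic} if the vertices receive $1,\dots,n$. In 1970, Kotzig and Rosa \cite{KR} asked whether every tree has an edge-magic labeling. In 1998, Enomoto, Llad\'o, Nakamigawa, and Ringel \cite{ELNR} conjectured that every tree has a super edge-magic labeling. Both statements are known for caterpillars, for various other special families, and for small trees; see Gallian's survey \cite{Gal}. To our knowledge, neither was known for almost all trees or for large trees of bounded degree.

In this paper, we prove both statements for all trees with sufficiently many non-leaf vertices. Our starting point is an idea used by Dai and Kelly \cite{DK} for reflecting queens, following Glock, Munh\'a Correia, and Sudakov \cite{GMS}. When the uniform weighting of a board overloads some diagonals, they replace it by a non-uniform weighting with suitable line sums, and then round this to a rainbow matching. An edge whose ends have labels $x$ and $y$ is a square $(x,y)$ of a board, and its sum is a diagonal, so we meet the same obstruction. In our problem, however, every permitted diagonal must be used, and the rounding has to be completed by absorption.

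\subsection{Related Labeling Problems}
An $n$-vertex tree is \emph{harmonious} if some surjection from its vertices to $\Z_{n-1}$ gives distinct sums along the edges. In 1980, Graham and Sloane \cite{GS} conjectured that every tree is harmonious. In 1991, Hovey \cite{Hov} conjectured that every tree is \emph{$q$-cordial} for every $q$. This asks for a labeling by $\Z_q$ in which both the labels and the edge sums are distributed as evenly as possible. Montgomery, Pokrovskiy, and Sudakov \cite{MPS} proved an approximate form of the Graham--Sloane conjecture, using a group of order $n+o(n)$. The closest result to ours is due to M\"uyesser and Pokrovskiy \cite{MP2}, who in 2025 proved that conjecture for large trees of bounded degree.

A tree is super edge-magic if and only if some bijection from its vertices to an interval gives $n-1$ consecutive edge sums \cite{FIM}. Indeed, one then numbers the edges in decreasing order of their sums. Reducing modulo $n-1$ or $q$ shows that such a tree is harmonious and $q$-cordial.

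\subsection{Algebraic Formulation}
All intervals are intervals of integers. We write $\Sigma P$ for the sum of a multiset $P$. A vertex is \emph{internal} if it is not a leaf, and $d(v)$ is the number of leaves adjacent to $v$.

\begin{definition}\leavevmode
\begin{itemize}
\item A \emph{standard labeling} of $T$ is a bijection $g$ from $V(T)$ to an interval $[A,B]$ whose edge sums $g(u)+g(v)$ are exactly the elements of $[A+1,B]$.
\item Let $P$ be a multiset of integers, called \emph{shifts}, and let $X$ and $S$ be sets of integers, called \emph{labels} and \emph{sums}. A \emph{matching} is a family of triples $(p,x,x+p)\in P\times X\times S$ that uses each label, each sum, and each copy of a shift at most once. It is \emph{perfect} if it uses all of them.
\item The triple $(P,X,S)$ is \emph{balanced} if $|P|=|X|=|S|$ and $\Sigma P+\Sigma X=\Sigma S$.
\end{itemize}
\end{definition}

An unlabeled leaf whose neighbor has label $p$ acts as a shift $p$. We will obtain balance from the identity
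\begin{equation}\label{eq:sum}
\sum_{uv\in E(T)}(g(u)+g(v))=\sum_{v\in V(T)}\deg(v)g(v).
\end{equation}

\begin{theorem}\label{thm:main}
There is a constant $k_0$ such that every tree with at least $k_0$ internal vertices is super edge-magic.
\end{theorem}

\begin{corollary}
Every tree with at least $k_0$ internal vertices is edge-magic, harmonious, and $q$-cordial for every $q$. In particular, this holds for almost all trees, and for every large $n$-vertex tree of maximum degree at most $n/k_0$.
\end{corollary}

Section~\ref{sec:match} constructs the weighting and uses it to find perfect matchings. Section~\ref{sec:proof} applies these results to trees. The conjectures remain open for trees with fewer than $k_0$ internal vertices, that is, for trees obtained by attaching leaves to one of finitely many trees.

\section{The Matching Lemmas}\label{sec:match}

Throughout, $m$ is large and $I=[-m,m]$. We write $a\ll b$ when $a$ is sufficiently small in terms of $b$, and we take reciprocals of such constants to be integers. ``With high probability'' refers to $m\to\infty$.

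\begin{lemma}\label{lem:weight}
There is a symmetric weighting $w$ of the hexagon $\{(x,y):x,y,x+y\in I\}$, with values between $1/(20m)$ and $2/m$, such that for every $c\in I$, each of the lines $x=c$, $y=c$, and $x+y=c$ has weight $1$.
\end{lemma}

\begin{proof}
Start with $w_0(x,y)=\max\{|x|,|y|,|x+y|\}/(m(m+1))$, a discrete form of the hexagonal strategy in the Colonel Blotto game \cite{GW}. For $c\ge0$, the numerators on the line $x=c$ add up to $c(c+1)+2\sum_{i=c+1}^m i=m(m+1)$. The other lines follow by symmetry.

Let $t=\lfloor m/4\rfloor$. For all $|a|,|b|\le m/10$, add $1/(20m)$ at the points $(a,b)+\{(0,0),(t,t),(2t,-t)\}$ and subtract it at $(a,b)+\{(0,t),(t,-t),(2t,0)\}$. This preserves all line sums. The six boxes are disjoint and lie in the hexagon. We have $w_0\ge1/(11m)$ outside the first box and $w_0\ge 1/(10m)$ in the last three. Averaging the result with its transpose gives $w$.
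\end{proof}

We use McDiarmid's inequality \cite{McD}. If changing the $i$th of some independent variables changes $f$ by at most $c_i$, then $\Prob(|f-\E f|\ge t)\le2\exp(-2t^2/\sum c_i^2)$, and $f$ has variance at most $\sum c_i^2$. With $O(m)$ variables and $c_i=O(1/m)$, a deviation of $m^{-1/3}$ has probability $\exp(-\Omega(m^{1/3}))$, which allows union bounds over polynomially many events. This last bound also holds for a function of two independent random permutations of $O(m)$ points that changes by $O(1/m)$ under a transposition.

Our rounding tool is a standard consequence of the following theorem of Kahn \cite{Kahn}. For all $r$ and $\eps'>0$, if a hypergraph with edges of size at most $r$ has a fractional matching of total weight $W$ in which every pair of vertices has sufficiently small weight, then it has a matching of size at least $(1-\eps')W$.

A \emph{request} is a probability distribution on sets of \emph{resources}. The \emph{load} of a resource, or of a pair of resources, is the sum over all requests of the probability of containing it.

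\begin{lemma}\label{lem:pack}
Let $1/m\ll\eps\ll\alpha,1/C$. Consider at most $Cm$ requests and at most $Cm$ resources. Suppose that each request is supported on sets of size at most $C$ and contains any given resource with probability at most $C/m$. If
\begin{enumerate}
\item all but $\eps m$ resources have load at most $1-\alpha$, and
\item every pair of resources has load at most $\eps$,
\end{enumerate}
then we can choose pairwise disjoint sets, one from the support of each request.
\end{lemma}

\begin{proof}
Set each resource aside independently with probability $\alpha/2$. Multiply the probability of a set $Q$ by $(1-\alpha/2)^{-|Q|}$ if it avoids these resources, and by $0$ otherwise. With high probability, each request now has total weight $1+o(1)$, and originally had probability at least $(\alpha/2)^C/2$ of lying entirely among the resources set aside.

If a resource satisfying (1) is not set aside, its new load has mean at most $1-\alpha/2$ and variance $O(\eps)$. We may therefore assume that only $O(\eps m)$ resources have new load above $1$. Discard the sets containing them, which have total weight $O(\eps m)$, and divide all weights by $1+o(1)$. Adjoining to each set a vertex for its request gives a fractional matching. Kahn's theorem satisfies all but $\eps'm$ requests, where $\eps\ll\eps'\ll\alpha,1/C$. Satisfy the others greedily from the resources set aside. Earlier choices exclude probability at most $C^2\eps'$ from any request, so this succeeds.
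\end{proof}

Let $(\xi_y)_{y\in\Z}$ be independent and let $\Phi\subset\Z$ be finite. A family of random sets or multisets is \emph{$\Phi$-local} if the multiplicities of each integer $x$ are determined by $(\xi_y:y\in x+\Phi)$. Two integers are \emph{close} if their difference lies in $\Phi-\Phi$. The multiplicities at pairwise non-close integers are independent.

The next lemma is an integer counterpart of the random Hall--Paige theorem of M\"uyesser and Pokrovskiy \cite{MP1}. Like their proof, ours adapts Montgomery's distributive absorption \cite{Mon} to a zero-sum constraint. It will be important that $\gamma$ does not depend on $D$.

\begin{lemma}\label{lem:exact}
For every $\beta\in(0,1]$ there is $\gamma>0$ such that for every $D$ there is $\theta>0$ with the following property. Let $|\kappa|\le\gamma$ and let $\Psi$ be $\emptyset$ or $\{-2,2\}$. Let a set $X\subseteq\Z$ and a multiset $P$ on $I$, with multiplicities $\nu(p)\le D$, be $\Phi$-local, where $|\Phi|$ is bounded. Suppose that $\E\nu(p)=\beta-\kappa$ on $I$, that $\Prob(x\in X)=\beta$ for all $x$, and that $\Prob(Q\subseteq X)\ge\beta^{|Q|}$ whenever $Q-Q$ avoids $\Psi$. Call $y$ \emph{admissible} if $\E[\nu(p)1_X(p+y)]\ge\beta^2/2$ for all $p\in I$.

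Then, with high probability, every balanced triple $(P',X',S')$ with entries in $[-1.1m,1.1m]$ has a perfect matching, provided that
\begin{enumerate}
\item $P\setminus P'$, $X'\triangle(X\cap I)$, and $S'\triangle(X\cap I)$ have size at most $\theta m$, and
\item $P'$ avoids $\Psi$ and every element of $X'$ is admissible.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $\gamma\ll\rho\ll\eta\ll\beta$ and $\theta\ll\alpha\ll\gamma,1/D$. The constants in terms $O(\theta)$ and $O(\alpha)$ will not depend on $\Phi$.

\step{Step 1: the template.}
Let $h=\lceil\eta|I|\rceil$ and $t=\lfloor(3\rho+\kappa)|I|\rfloor$. Montgomery \cite{Mon} showed that for large $h$ there is a bipartite graph of maximum degree at most $100$, with parts $U$ and $Y\cup Z$ where $|U|=3h$ and $|Y|=|Z|=2h$, that has a perfect matching after any $h$ vertices of $Z$ are deleted. Delete $h-t$ vertices of $Z$, and subdivide every edge twice, adding the new vertices to $U$ and $Y$. Now $|Z|=h+t$, $|U|,|Y|\le303h$, and each vertex of $U$ has at most one neighbor in $Z$. Deleting any $t$ vertices of $Z$ leaves a graph with a perfect matching.

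\step{Step 2: gadgets.}
A \emph{gadget} with \emph{terminals} $z_1,\dots,z_d$ is specified by integers $x,x',a_1,\dots,a_{d-1}$. Put
\[
p_i=z_i-x,\quad q_i=x'-z_i,\quad a_i'=a_i+p_{i+1}-q_i,\quad b_i=a_i+p_i,\quad b_i'=a_i+p_{i+1}.
\]
The gadget \emph{owns} the $2d$ shifts $p_i,q_i$, the $2d-1$ labels $x,a_i,a_i'$, and the $2d-1$ sums $x',b_i,b_i'$. Since $p_i+q_i$ does not depend on $i$, the labels $a_i,a_i'$ can be matched to $b_i,b_i'$ using either $p_i,q_i$ or $p_{i+1},q_{i+1}$. Any one pair $p_i,q_i$ can thus be left for the triples $(p_i,x,z_i)$ and $(q_i,z_i,x')$. Hence the gadget can match everything it owns together with any one terminal, which it uses as both a label and a sum.

Let $I'=[-\lfloor m/2\rfloor,\lfloor m/2\rfloor]$. Each vertex of $U$ has an \emph{ideal} random gadget, with one terminal for each neighbor. The terminals are independent, and are uniform in $I$ for a neighbor in $Z$ and in $I'$ for a neighbor in $Y$. Next, $x$ and $x'$ are independent and uniform among the points of $I$ within $0.9m$ of all terminals. Finally, each $a_i$ is uniform subject to $a_i,a_i',b_i,b_i'\in I$. Every choice has at least $m/10$ options. The terminals and owned values are pairwise non-proportional linear forms in these choices, so any two take prescribed values with probability $O(m^{-2})$. If pairwise non-close terminals are fixed, each owned value has point probabilities $O(1/m)$, and two values are close with probability $O(1/m)$. Indeed, the only differences that are then constant are differences of terminals.

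\step{Step 3: marks and weights.}
Split $I$ into four nearly equal intervals. Let $x_1$ be uniform in $I$, and let $x_2,x_3$ be independent and uniform in the interval containing $x_1$. Put $\psi(p)=|I|\Prob(x_2-x_1=p)$. Then $\psi\le4$, and $\psi(p)\ge1/2$ for $|p|\le0.4m$. Make each copy of $p$ in $P$ a \emph{reserve} shift independently with probability $\rho\psi(p)/(\beta-\kappa)$.

Let $\pi_Z=|Z|/|I|+4\theta$ and $\pi_Y=|Y|/|I'|+4\theta$. Independently give each point of $X\cap I$ at most one mark: $Z$ with probability $\pi_Z/\beta$, or, if it lies in $I'$, $Y$ with probability $\pi_Y/\beta$. By McDiarmid's inequality, with high probability $|X\cap I|$ and the numbers of marks and reserve shifts are within $o(m)$ of their means, and the following hold.
\begin{enumerate}
\item[(P1)] Let $y$ be admissible, and let $J\subseteq I$ be an interval of length $m/100$ whose points are within $0.4m$ of both $y$ and $s$. Then at least $\eta\rho^2m/(100D)^2$ points $z\in J$ are marked $Z$ and have reserve shifts of values $z-y$ and $s-z$.
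\item[(P2)] If $|\sigma|\le1.11m$, at least $\rho^3m^2/10^6$ ordered triples of reserve shifts, each within $m/100$ of $\sigma/3$, have sum $\sigma$. At most $100\rho^2m$ ordered pairs of reserve shifts have any given sum.
\item[(P3)] If $Q$ has at most ten points, diameter at most $1.7m$, and no difference in $\Psi$, then at least $\eta^{10}m/4$ translates of $Q$ are entirely marked $Z$.
\end{enumerate}

Delete a uniformly random $t$-subset of $Z$ and take a perfect matching of the rest of the template. Let each ideal gadget use the terminal given by this matching, and let $w_1(p,x)$ be the expected number of occurrences of $(p,x,x+p)$. Let $w_2(p,x)=3\rho|I|\Prob(x_1=x,\,x_2=x+p)$. Both functions are supported on the hexagon and are $O(\eta/m)$ with an absolute constant. By Lemma~\ref{lem:weight},
\[
w_3:=(\beta-\kappa)w-w_1-w_2\ge\beta w/2 .
\]
Let $W$ be the total weight of $w_3$. We make three kinds of requests:
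\begin{itemize}
\item for each vertex of $U$, the values owned by its gadget;
\item for each reserve shift $u$, two \emph{partner} shifts, distributed as $(x_3-x_2,x_1-x_3)$ given $x_2-x_1=u$;
\item $\lfloor(1-\alpha)W\rfloor$ single triples $(p,x,x+p)$, each with distribution $w_3/W$.
\end{itemize}
Let $a(x)=\beta-\pi_Z-\pi_Y1_{I'}(x)$, the probability that $x\in I$ is an unmarked point of $X$. Let $a'(p)=\beta-\kappa-\rho\psi(p)$, the mean of the number $\nu_0(p)$ of non-reserve copies of $p$.

The label and sum marginals of $w_1$ at $x$ equal the corresponding expected use by owned values, plus $h/|I|+1_{I'}(x)|Y|/|I'|$. Those of $w_2$ equal $3\rho$. The shift marginal of $w_2$ is $3\rho\psi(p)$, while partners have expected use $2\rho\psi(p)$. Consequently, under these ideal distributions, the expected total use of a label or sum $x$ is at most $a(x)-\alpha\beta/2+O(\theta)$, and that of a value $p$ as a shift is at most $a'(p)-\alpha\beta/2$.

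\step{Step 4: packing.}
The resources are the unmarked points of $X\cap I$, once as labels and once as sums, and the non-reserve shifts. Multiply the probability of each outcome by $1[x\text{ is a resource}]/a(x)$ for each requested label or sum $x$, and by $\nu_0(p)/a'(p)$ for each requested shift $p$. Choose the copy of $p$ uniformly. Give weight zero to outcomes in which two values are close, counting the terminals or the reserve shift among the values. By Step 2 and McDiarmid's inequality, with high probability each request has total weight $1+o(1)$, for every possible choice of pairwise non-close terminals.

For a label, sum, or shift value $e$, let $G_e$ be the total weight of outcomes using $e$, with the factor for $e$ omitted. The load of a corresponding resource is $G_e/a(e)$ or $G_e/a'(e)$. Define $\widetilde G_e$ in the same way, but average over ideal terminals, with an extra factor $1[z\text{ has the right mark}]/\pi$ for each terminal $z$, where $\pi$ is $\pi_Y$ or $\pi_Z$. By independence, $\E\widetilde G_e$ is at most the ideal use of $e$. Outcomes that use $e$ and involve another specified integer have total weight $O(1/m)$. Thus, with high probability, every $\widetilde G_e$ is at most its ideal value plus $o(1)$. Fix $P$, $X$, the marks, and the reserve with all these properties.

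Now let $(P',X',S')$ be given. Map $Y$ and $Z$ by uniformly random injections to correspondingly marked points of $X'\cap S'$, and use the images as terminals. When the images are chosen one at a time, at least $\theta m$ options always remain, and only $O(1)$ of them create close terminals in a gadget. Hence, with probability bounded away from zero, no gadget has close terminals. The mean of $G_e$ is at most $(1+O(\theta))\widetilde G_e$, and every pair has mean load $O(1/m)$. A transposition changes these quantities by $O(1/m)$. We may therefore fix injections with no close terminals in a gadget, all loads at most $1-\alpha/5$, and all pair loads $o(1)$.

Discard the resources missing from $(P',X',S')$ and the shifts equal to zero. Drop the requests of reserve shifts that are missing or zero. Each remaining request loses weight $O(\theta)$, so after normalizing we can apply Lemma~\ref{lem:pack}. We obtain disjoint gadgets, single triples, and \emph{units}, where a unit is a reserve shift with its two partners. Each unit has sum zero and entries of absolute value at most $m/2+1$.

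Call the remaining non-terminal labels, non-terminal sums, and shifts \emph{loose}. Summing the marginals in Step 3 shows that at most $3\alpha m$ labels are loose, and equally many sums. Since $|P'|=|X'|$ and $|Y|+|Z|-|U|=t$,
\begin{equation}\label{eq:count}
\#\{\text{loose shifts}\}+3\,\#\{\text{units}\}-\#\{\text{loose labels}\}=t.
\end{equation}
In particular, at most $3\gamma m$ shifts are loose.

\step{Step 5: the loose elements.}
Pair each loose label $x$ with a loose sum $s$. Join them by a path $x,z_1,\dots,z_7,s$ through unused terminals of $Z$, whose steps are reserve shifts from unused units. To do so, fix seven intervals of length $m/100$ in $I$ such that all resulting steps have length at most $0.4m$, and apply (P1) to each in turn. Only $O(\alpha m)$ choices are excluded. Each step is a triple of our matching. The partners of the shifts used become loose.

Now at most $4\gamma m$ shifts are loose, and by balance their sum is zero. Order the nonzero ones as $q_1,\dots,q_r$ so that all partial sums lie in $[-1.1m,1.1m]$, by always stepping towards zero. Choose $|c|\le m/100$ such that no $\sigma_i=c+q_1+\dots+q_i$ lies in $[-2,2]$, and read indices modulo $r$. For each $i$, use (P2) to choose three unused units whose reserve shifts have sum $\sigma_i$. Earlier choices exclude $O(\gamma\rho^2m^2)$ triples, with an absolute constant, so many triples remain.

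For each $i$, form a closed walk. Go from $0$ to $\sigma_{i-1}$ by the reserve shifts chosen for $i-1$, then to $\sigma_i$ by $q_i$, and then back to $0$ by the six partners chosen for $i$. Take the partners unit by unit, with the smaller one first. This walk has diameter at most $1.7m$. We can ensure that no two of its ten points have difference in $\Psi\cup\{0\}$. This already holds for $0,\sigma_{i-1},\sigma_i$. Any other failure, when a triple of units is chosen, confines one shift, or a signed sum of two shifts from different units, to $O(1)$ values. It therefore excludes only $O(m)$ triples.

Each unused unit also forms a closed walk, as does each zero shift. By (P3), we can greedily translate all these walks onto disjoint sets of unused terminals of $Z$, since they need only $O(\rho m)$ points and $\rho\ll\eta$. By \eqref{eq:count}, exactly $t$ terminals of $Z$ have now been used, each as a label and as a sum. The template assigns the other terminals to the gadgets, which completes the matching.
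\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

Root $T$ at an internal vertex and fix a breadth-first order. As a vertex moves forward in this order, its parent never moves backward. Hence labels that increase along the order give distinct edge sums, an observation familiar from work on indexable graphs \cite{AG}. An \emph{anchor} is a nonempty set of internal vertices labeled, increasingly along this order, by an interval containing $0$.

The theorem follows from four lemmas. The first removes large groups of leaves, and the others treat three kinds of trees.

\begin{lemma}\label{lem:prune}
Let $H$ be a nonempty set of vertices with $d(v)\ge5$. We can label $H$ as an anchor and delete leaves adjacent to $H$ so that each vertex of $H$ keeps a leaf, at most $20|H|$ such leaves remain, and any standard labeling of the smaller tree that extends the anchor extends to one of $T$.
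\end{lemma}

\begin{lemma}\label{lem:few}
There is $\lambda>0$ such that, for large $n$, in every $n$-vertex tree with at most $\lambda n$ leaves, every anchor of size at most $\lambda n$ extends to a standard labeling.
\end{lemma}

\begin{lemma}\label{lem:parents}
For every $\lambda>0$ there is $\delta>0$ such that, for large $n$, in every $n$-vertex tree with at least $\lambda n$ vertices adjacent to leaves, every anchor of size at most $\delta n$ extends to a standard labeling.
\end{lemma}

\begin{lemma}\label{lem:many}
There is $L$ such that, for every $D$ and all large $k$, every tree with $k$ internal vertices and $\sum_v\min\{d(v),D\}\ge Lk$ is super edge-magic.
\end{lemma}

\subsection{Removing Leaves}
Hall \cite{Hall} proved that any $M$ elements of $\Z_M$ with sum zero, repetitions allowed, can be ordered as $(p_x)_{x\in\Z_M}$ so that the elements $x+p_x$ are distinct.

\begin{lemma}\label{lem:hall}
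Let $\Omega$ be a multiset of $M$ integers with sum $jM$, where $j\in\Z$. There is a bijection $\pi:\Z\to\Z$ such that $\pi(x)-x$ runs through $\Omega$ on any $M$ consecutive integers. Say that the \emph{arc} $(x,\pi(x))$ \emph{crosses} $c$ if exactly one of $x<c$ and $\pi(x)<c+j$ holds. Then equally many arcs cross each $c$ in the two directions, and the average number of crossing arcs is $\frac1M\sum_{p\in\Omega}|p-j|$.
\end{lemma}

\begin{proof}
Extend Hall's ordering periodically and put $\pi(x)=x+p_x$. An arc with shift $p$ crosses $|p-j|$ integers, which gives the average. The signed number of crossings does not depend on $c$, since $\pi$ is a bijection, and its average is $\frac1M\sum(p-j)=0$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:prune}]
Let $K=|H|$ and label $H$ increasingly by an interval $[a,b]$. Set aside five leaves at each vertex of $H$, and let $\Omega$ be the multiset of shifts of the other leaves adjacent to $H$. Translate the labels so that $0\in[a,b]$ and $M:=\Sigma\Omega$ satisfies $0\le M\le|\Omega|$.

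The $M$ smallest shifts have sum at most $M$. The $M$ largest have sum at least $M$, because either they are all positive or all the others are nonpositive. Exchanging one shift at a time, we find a partition $\Omega=\Omega_0\cup\Omega_1$ with $|\Omega_1|=M$ and $|\sum_{p\in\Omega_j}(p-j)|\le K$ for $j=0,1$.

Take a minimal submultiset of $\Omega_j$ with the same value $\sigma$ of $\sum(p-j)$. Order it by always stepping towards $\sigma$. Its partial sums are distinct and within $K$ of $\sigma$, so it has at most $2K$ elements. Remove it from $\Omega_j$, and empty $\Omega_j$ if fewer than $2K$ shifts remain. Now $\Sigma\Omega_j=jM_j$, where $M_j=|\Omega_j|$.

Apply Lemma~\ref{lem:hall} and keep the arcs from $[0,M_j-1]$ to $[j,M_j+j-1]$. At each end, equally many labels and sums are unmatched. Match the labels in increasing order to the sums in decreasing order, so that the new shifts are distinct. At the left end we have $0\le x<j-a$ and $j\le s<b$, so $s-x\in[a,b]$, and the right end is symmetric. Four of the five leaves set aside at each vertex therefore suffice for the four ends.

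Delete the leaves used in these two matchings. At most $13K$ leaves remain adjacent to $H$. Given a standard labeling of the smaller tree by $[A,B]$, translate the matching for $j=1$ to the labels $[A-M_1,A-1]$, and the one for $j=0$ to $[B+1,B+M_0]$. The result is standard.
\end{proof}

\subsection{Labeling Most of the Tree}
As in the work on approximately graceful trees \cite{AAGH,LPW}, we first cut the tree into small pieces.

\begin{lemma}\label{lem:cut}
Let $H$ be an anchor in an $n$-vertex tree $T$.
\begin{enumerate}
\item Every set of at most $\omega n$ vertices lies in a set $C$ of at most $4\omega n$ vertices such that the components of $T-C$ have at most $1/\omega$ vertices and no vertex outside $C$ has two neighbors in $C$.
\item For every $C\supseteq H$, the anchor extends to an injection $g:C\to[-7|C|,7|C|]$ with distinct sums on $T[C]$.
\end{enumerate}
\end{lemma}

\begin{proof}
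For (1), repeatedly take a lowest vertex whose remaining subtree has more than $1/\omega$ vertices, add it to the set, and remove that subtree. This adds at most $\omega n$ vertices. Then repeatedly add vertices with at least two neighbors in the set. Each addition reduces the number of components that the set induces, so its size at most doubles.

For (2), label $C\setminus H$ increasingly in breadth-first order, starting from $5|C|$. Skip a value for $v$ only if its parent lies in $H$ and the sum on that edge would equal the sum on an edge from an earlier vertex of $C\setminus H$ to a child in $H$. The sums tested increase strictly, so fewer than $|C|$ values are skipped. Edges with zero, one, and two ends in $H$ have sums in disjoint ranges. All other coincidences are excluded by monotonicity.
\end{proof}

In the next lemma, each edge has an \emph{offset} $0$ or $2$, which is added to its sum.

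\begin{lemma}\label{lem:approx}
Let $1/n\ll\eps\ll1/r,\omega$ and $\omega\ll\alpha$, and let $m=\lfloor n/2\rfloor$. Let $F$ be a forest with offsets on at most $n$ vertices. Let $C$ be an independent set, labeled injectively in $[-\omega n,\omega n]$, whose vertices have degree at most $\eps n$. Suppose that the components of $F-C$ have at most $r$ vertices and that no vertex has two neighbors in $C$. Let $V_0,\dots,V_b$ partition $V(F)\setminus C$. Let $L_0,\dots,L_b,S$ be $\Phi$-local random sets, with $|\Phi|\le r$ and the $L_i$ disjoint, such that for all $x$ and $s$,
\begin{enumerate}
\item $\Prob(x\in L_i)=\pi_i\ge(1+\alpha)|V_i|/n$ and $\Prob(s\in S)=\pi_S\ge(1+\alpha)e(F)/n$, where $\pi_i,\pi_S\ge1/r$, and
\item $\Prob(x\in L_i,\ s\in S)\ge1/r$ whenever $V_i$ has a neighbor in $C$.
\end{enumerate}
Let $N$ be a union of at most four intervals of length at most $\omega n$. Then, with probability at least $1/2$, we can label each $V_i$ injectively in $(L_i\cap I)\setminus N$ so that the edge sums of $F$ are distinct and lie in $(S\cap I)\setminus N$.
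\end{lemma}

\begin{proof}
Delete from the weighting $w$ every square for which $x$, $y$, or $x+y$ is within $2\omega n$ of $N\cup\{-m,m\}$. Each remaining row has weight $1-O(\omega)$. Normalize the result to a symmetric distribution on pairs. Label each component of $F-C$ by the stationary Markov chain in which every edge has this distribution. All labels and sums, including sums on edges to $C$, lie in $I\setminus N$ and have point probabilities at most $(1+O(\omega))/n$.

Call the label of a vertex and the sum on its edge to $C$ \emph{linked}. Two unlinked values in a component take prescribed values with probability $O(n^{-2})$. Here and below, constants may depend on $r$. Give weight zero to outcomes with two close unlinked values. Multiply the probability of every other outcome by $1_{L_i}(x)/\pi_i$ for each label $x$ of a vertex in $V_i$, and by $1_S(s)/\pi_S$ for each sum $s$.

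With high probability, each component has total weight $1+o(1)$, unless it has a linked pair whose fixed difference makes it close. There are $O(\eps n)$ exceptional components. By (2), with high probability their total weights are bounded away from zero. After normalizing, all point probabilities are $O(1/n)$, and the exceptional components add $O(\eps)$ to any load.

Every pair of resources has load $O(\eps)$, by the degree bound on $C$. Before normalizing, the load from the other components on an available label or sum has mean at most $(1+O(\omega))/(1+\alpha)$, with an absolute constant. Its variance is $O(\eps)$, because the effects of the variables $\xi_y$ are each $O(\eps)$ and add up to $O(1)$. By the inequalities of Chebyshev and Markov, with probability at least $2/3$ all but $O(\eps n)$ resources have load at most $1-\alpha/4$. Lemma~\ref{lem:pack} completes the proof.
\end{proof}

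\subsection{Trees with Few Leaves}
If the neighbors of a vertex of degree two have labels $p$ and $p+2$, then its label $x$ produces the sums $x+p$ and $x+p+2$. Such a vertex acts as a shift once the unused sums are grouped in pairs.

\begin{proof}[Proof of Lemma~\ref{lem:few}]
Take $\gamma,\theta$ from Lemma~\ref{lem:exact} with $\beta=1/100$ and $D=1$. Let $\lambda\ll\omega\ll\alpha\ll\zeta\ll\gamma,\theta$. Put $B=m=\lfloor n/2\rfloor$ and $A=m-n+1$.

Apply Lemma~\ref{lem:cut}(1) to the anchor, the vertices of degree other than two, and their neighbors. Label the internal vertices of the resulting set $C$ by Lemma~\ref{lem:cut}(2). If $2$ or $-2$ is unused, give it to a vertex at distance at least three from $C$ and add that vertex to $C$. Next, label the $\ell$ leaves so that
\begin{equation}\label{eq:two}
\sum_v(\deg(v)-2)g(v)=\Sigma[A+1,B]-2\Sigma[A,B].
\end{equation}
The right side is $m$ or $-1$, and the positive coefficients on the left add up to $\ell-2$. Thus \eqref{eq:two} prescribes an average leaf label $\mu$ with $|\mu|\le m/2+O(\omega n)$. Each leaf has $O(\omega n)$ values that would repeat a label or a sum. Choose the labels greedily, keeping the total of the first $i$ within $O(\omega n)$ of $i\mu$, and choose the last two together to get the exact total. Let $N$ consist of intervals of length $O(\omega n)$ around $0$, $\mu$, and $\pm m$ that contain all labels and sums used so far, with a margin of $\omega n$.

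The forest $T-C$ consists of $O(\omega n)$ paths. In it, choose $n_2=\lceil\zeta n\rceil$ \emph{long} paths on $15$ vertices and $n_1=\lceil(\beta+\alpha)n\rceil-7n_2$ \emph{short} paths on three vertices. Choose them disjoint and not adjacent to each other or to $C$. Form $F$ by deleting the edges inside $C$ and the interiors of the long paths, and contracting each short path to a vertex. Give one edge at each contracted vertex offset $2$. A label $p$ on this vertex stands for labels $p$ and $p+2$ on the ends of the short path.

Let the $\xi_x$ be uniform real numbers between $0$ and $1$. Call $x$ \emph{isolated} if $\xi_x\le1/10<\xi_{x-2},\xi_{x+2}$. According to the value of $\xi_x$, divide some isolated points into disjoint sets $X$ and $P$ of densities $\beta$ and $\beta+2\alpha-7\zeta$. Then $X$ and $P\cap I$ satisfy the hypotheses of Lemma~\ref{lem:exact} with $\Psi=\{-2,2\}$, and every $y\notin\{-2,0,2\}$ is admissible.

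Apply Lemma~\ref{lem:approx}, with a constant multiple of $\omega$. The contracted vertices use $P$, the other vertices avoid $X\cup P\cup(P+2)$, and the sums avoid $X\cup(X+2)$. Up to $o(1)$, the proportions required are at most $\beta+\alpha-7\zeta$, $1-3\beta-3\alpha+8\zeta$, and $1-2\beta-2\alpha$. The densities available are $\beta+2\alpha-7\zeta$, $1-3\beta-4\alpha+14\zeta$, and $1-2\beta$, which gives (1). Condition (2) follows by prescribing a bounded number of the $\xi_y$. Fix an outcome for which this labeling exists and all the high-probability properties used below hold.

Call $\{x,x+2\}\subseteq[A+1,B]$ a \emph{pair} if $x\in X$ and both sums are unused. Call every other unused sum in $[A+1,B]$ \emph{single}. There are $2n_1+14n_2$ unused sums, so the number of singles is even and at most $3\alpha n$.

We claim that a long path with end labels $u,v$ can be labeled using six pairs and any two singles with $s_1+s_2\equiv u+v\pmod2$. Labels $y_0\equiv y_4\pmod 2$ can be joined through
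\[
y_1,\qquad y_2=(y_0+y_4)/2,\qquad y_3=y_0+y_1-y_2+2.
\]
The four sums are $t,t',t+2,t'+2$, where $t=y_0+y_1$ and $t'=y_1+y_2$. Choose $b\equiv u$ and $c\equiv s_1-b\pmod2$ within $m/100$ of $s_1/2$ and $s_2/2$. Use the edges $\{b,s_1-b\}$ and $\{c,s_2-c\}$, and join $u$ to $b$, $s_1-b$ to $c$, and $v$ to $s_2-c$ as above, each time with $y_1$ within $m/100$ of $-y_0/2$.

The $13$ new labels and the six values $t,t'$ lie in $I$ and are nonconstant affine functions of five parameters. The only constant differences between them are $\pm u$ and $\pm v$, which lie outside $[-2,2]$. By McDiarmid's inequality, with high probability, for all $u,v,s_1,s_2$ there are $\Omega(m^5)$ choices that make these values distinct points of $X$. Earlier choices exclude $O(\zeta m^5)$ of them. This proves the claim.

Break one pair into two singles, and treat the long paths in turn, leaving one to the end. If there are at least four singles and two have the required parity, use those two. Otherwise, break a pair of suitable parity and use one of its sums with an old single. If the first option fails with at least four singles, they all have the same parity, and the new single has the other parity. The first option then succeeds at the next path. Since $\alpha\ll\zeta$, exactly two singles remain for the last path.

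By \eqref{eq:sum} and \eqref{eq:two}, every completion to a bijection onto $[A,B]$ has edge sums totaling $\Sigma[A+1,B]$. Short paths and pairs contribute even amounts, so the last two singles have the required parity. Label the last long path.

Let $P'$ consist of the labels of the contracted vertices, $X'$ of the unused labels, and $S'$ of the smaller sums of the remaining pairs. Each has size $n_1$, and the same total shows that the triple is balanced. These sets differ from $P\cap I$, $X\cap I$, and $X\cap I$ in $O(\zeta n)$ elements. Neither $P'$ nor $X'$ meets $\{-2,0,2\}$. Lemma~\ref{lem:exact} now labels the middle vertices of the short paths.
\end{proof}

\subsection{Trees with Many Neighbors of Leaves}

\begin{proof}[Proof of Lemma~\ref{lem:parents}]
Let $\beta=\lambda/10$, $\Delta=\lceil4/\lambda\rceil$, and $m=\lfloor n/2\rfloor$. Take $\gamma,\theta$ from Lemma~\ref{lem:exact} with $D=1$. Let $\delta\ll\omega\ll\alpha\ll\beta,\gamma,\theta$, and choose $\omega\gg\eps_0\gg\dots\gg\eps_{6/\omega}$. For some $j$, the vertices with degree greater than $\eps_{j+1}n$ and at most $\eps_jn$ have total degree at most $\omega n/3$. Call a vertex \emph{heavy} if its degree exceeds $\eps_jn$. Apply both parts of Lemma~\ref{lem:cut} to obtain a labeled set $C$ containing the anchor, the heavy vertices, and the vertices of intermediate degree together with their neighbors.

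At least $4.5\beta n$ vertices outside $C$ have degree at most $\Delta$ and a leaf outside $C$. Call $\lceil(\beta+\alpha)n\rceil$ of them \emph{special}. Form $F$ by deleting one such leaf at each special vertex, the edges inside $C$, and the edges at heavy vertices. All offsets are zero.

The \emph{type} of a vertex of $F-C$ records whether it is special and which heavy neighbor it has, if any. Let $V_0$ consist of the non-special vertices with no heavy neighbor, so $|V_0|\ge3\beta n$. Let $V_1,\dots,V_b$ be the other types. Let $a_i$ be the label of the heavy neighbor for type $i$, or $0$ if there is none.

We choose the label sets so that the edges at heavy vertices automatically get distinct sums. The sets $\Phi_R=\{\sum c_ia_i:|c_i|\le R\}$ have size at most $(2R+1)^b$. Hence $|\Phi_{R+1}|\le(1+\omega)|\Phi_R|$ for some $R$ bounded in terms of $b$ and $\omega$. Give each integer an independent uniform real key and an independent color in $[0,b]$. Let $y(x)$ be the point of $x+\Phi_R$ with least key, so that $\Prob(y(x)=y(x+a_i))\ge1-2\omega$. Let $X$ contain each integer independently with probability $\beta$. For $i\ge1$, put
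\[
L_i=\{x: y(x)=y(x+a_i)\text{ has color }i,\text{ and }x,x+a_i\notin X\}.
\]
Choose the color probabilities so that $L_i$ has density $(1+\alpha/4)|V_i|/n+\alpha/(4b)$. These densities add up to at most $1-4\beta$, so color $0$ retains probability at least $\beta$. The sets $L_i$ are disjoint, and so are the sets $L_i+a_i$. Let $L_0$ be the complement of $X\cup\bigcup_{i\ge1} L_i$. Let $S$ be the complement of the union of $X$ and the sets $L_i+a_i$ for types with a heavy neighbor.

The densities of $L_0$ and $S$ exceed $|V_0|/n$ and $e(F)/n$ by at least $\alpha/2$. If type $i$ has no heavy neighbor, then $x\in L_i$ and $s\in S$ whenever $x,s\notin X$ and $y(x),y(s)$ have color $i$. Thus Lemma~\ref{lem:approx} applies with $\alpha/4$, with $\eps_{j+1}$, and with a constant multiple of $\omega$. Take $N$ to consist of sufficiently long intervals of length $O(\omega n)$ around $0$ and $\pm m$. We obtain a labeling of everything except the deleted leaves, with distinct labels and distinct sums of absolute value at most $m-\omega n$.

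Let $P$ be the union of the sets $L_i\cap I$ over the special types. It has density $\beta+O(\alpha)$, and every integer other than $0$ and the heavy labels is admissible. We may assume that the conclusion of Lemma~\ref{lem:exact} holds with $\Psi=\emptyset$, that $P$ and $X\cap I$ have their expected sizes up to $o(n)$, and that $\Sigma P=o(n^2)$. We may also assume that for every set $Q$ of at most $\Delta$ points, among any $\lceil\sqrt m\,\rceil$ consecutive translates of $Q$ in $I$, at least $\beta^\Delta\sqrt m/2$ lie in $X$.

It remains to arrange balance. Let $E=\sum_v(\deg(v)-1)g(v)$, to which leaves do not contribute. This is the total of the used sums, minus the total of the used labels, plus the total of the special labels. The first two sets differ from $I\setminus X$, and the third from $P$, in $O(\alpha n)$ elements. Hence $E=O(\alpha n^2)$.

Put $c=\beta/100$. We claim that for any $|z|\le cm$, relabeling one special vertex can change $E$ by $z+O(\sqrt m)$. Labels and sums are distinct, so at least $\beta n/2$ special vertices have their label and incident sums in $[-(1-2c)m,(1-2c)m]$. For each such $v$, consider $\lceil\sqrt m\,\rceil$ consecutive displacements around $z/(\deg(v)-1)$. At least $\beta^{\Delta+1}n\sqrt m/4$ of these moves put the new label and sums in $X$. Each point of $X$ already used as a label or sum excludes $O(\Delta\sqrt m)$ moves. Thus a legal move exists as long as only $O(\alpha n)$ moves have been made, where the constant may depend on $\beta$.

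After $O(\alpha n/c)$ moves we have $E=m+O(\sqrt m)$. Put $A=-E$ and $B=A+n-1$. Let $P'$ be the set of special labels, and let $X'\subseteq[A,B]$ and $S'\subseteq[A+1,B]$ be the unused labels and sums. By \eqref{eq:sum}, this triple is balanced. The labels $0$ and $a_i$ are used, and $\alpha\ll\theta,\beta$. Lemma~\ref{lem:exact} therefore labels the deleted leaves.
\end{proof}

\subsection{Trees with Many Leaves}
Here the order $n$ may be arbitrarily large in terms of $k$. We place most leaves by Hall's theorem and the last ones by Lemma~\ref{lem:exact}.

\begin{proof}[Proof of Lemma~\ref{lem:many}]
Take $\gamma$ from Lemma~\ref{lem:exact} with $\beta=1$. Fix an integer $K\ge\max\{300,1/\gamma\}$ and put $\kappa=1/K$. Choose $1/L\ll1/\Lambda\ll\eps\ll\kappa$, and let $m=k/\eps^2$. The constants in terms $O(\eps m)$ are absolute, while other error terms may depend on $D$.

\step{Step 1: helpers.}
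Vertices with more than $D$ internal neighbors contribute at most $2k$ to $\sum\min\{d(v),D\}$. Among the other internal vertices, one side of the bipartition contributes at least $(L-2)k/2$. Sort these by decreasing $d(v)$ and retain every $(1/\eps)$th vertex. The retained vertices have at most $\eps n$ leaves, and contribute at least $\eps(L-2)k/2-D$.

For each retained $h$, let $\ell_h$ be the largest multiple of $K$ not exceeding $\min\{d(h),D\}/\Lambda$. Then $\sum\ell_h\ge2m+1$. In breadth-first order, give the vertices with $\ell_h>0$ consecutive intervals of length $\ell_h$, starting at $-m$, until $I$ is covered. Call these vertices \emph{helpers}. Choose their labels independently and uniformly in their intervals. Let $P$ contain $(1-\kappa)\ell_h$ copies of $g(h)$ whenever $g(h)\in I$, and let $\nu$ be its multiplicity function.

The leaves at helpers supply $\Lambda$ copies of $P$. We have $\E\nu(p)=1-\kappa$ on $I$ and $\Sigma P=O(m)$, and every interval $J\subseteq I$ has $\nu(J)=(1-\kappa)|J|+O(1)$. With high probability, the conclusion of Lemma~\ref{lem:exact} holds with $X=\Z$ and $\Psi=\emptyset$, and every element of $I$ is both a sum and a difference of two values in $P$. Also, with high probability, all sets $Q,Q'$ of size at most $5m$ satisfy
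\begin{equation}\label{eq:mix}
\sum_{x\in Q,\,s\in Q'}\nu(s-x)=(1-\kappa)\,|\{(x,s)\in Q\times Q':|s-x|\le m\}|+o(m^2).
\end{equation}
Indeed, McDiarmid's inequality on a net of frequencies shows that the Fourier transform of $\nu-\E\nu$ is uniformly $o(m)$, and Parseval's identity gives \eqref{eq:mix}.

\step{Step 2: the other internal vertices.}
For an integer $c$, give the $i$th internal non-helper in breadth-first order the \emph{range} $c+600i+[0,300]$. The range of a helper is its label, and the range of an internal edge is the sumset of the ranges of its ends. With high probability, the following holds for all $|c|,|x|\le3m$.
\begin{quote}
$(*)$ The sum of $\nu(g(h))$ over helpers $h$ for which $x+g(h)$ is in the range of an edge not containing $h$, or $x-g(h)$ is in the range of another vertex, is at most $m/200$.
\end{quote}
This sum has mean at most $1000k$ by independence, and moving one helper changes it by $O(1)$. Fix helper labels with all the above properties.

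Let $E=\sum_v(\deg(v)-1)g(v)$. The coefficients add up to $n-2$, and those of the helpers add up to some $W$ with $\Lambda m\le W\le2\eps n$. Choose $c$ so that $|E|\le n$ when the non-helpers are at the left ends of their ranges. Then all their ranges lie within $O(\eps m)$ of zero.

We choose their labels among the first $300$ points of their ranges, so that labels and internal sums are distinct both as chosen and after adding $1$ to every non-helper label. An internal edge has a helper as its parent, as its child, or as neither. Within each of these three kinds, sums increase in breadth-first order, and the left ends of the ranges increase by at least $300$ every two edges. Hence each edge range meets at most $30$ others.

Impose a constraint for each pair of disjoint edges of different kinds whose ranges meet. Charge it to a non-helper that is the child in one of the two edges. Each vertex is charged at most $30$ times, and a constraint involves at most four non-helpers. Thus every set of non-helpers has a vertex in at most $120$ of the constraints whose non-helpers all lie in that set. In the resulting degeneracy order, constraints exclude at most $240$ values at each vertex, and helper labels exclude at most four more. A greedy choice succeeds.

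Write $E=(j-1)(n-1)-A$ with $0\le-A<n-1$, and put $B=A+n-1$. Then $|j|\le305$. The values of $E$ for our two labelings differ by $-(W+1)$ modulo $n-1$, so one of them has $-A,B\ge\Lambda m/2$. Fix that labeling. We will complete it with labels $[A,B]$ and sums $[A+j,B+j-1]$. By \eqref{eq:sum}, the shifts of the leaves and the unused labels and sums form a balanced triple.

\step{Step 3: dividing the leaves.}
Let $b=1000(K-1)$. Divide $[A,B]$, from left to right, into an interval $R_1$, the \emph{central zone} $[-2m,2m]$, $b$ \emph{blocks} of length $2m+1$, and an interval $R_2$. Put $j_1=j$ and $j_2=j-1$. The sums assigned to $R_i$ are $R_i+j_i$, those assigned to a block are its translate by $j-1$, and those assigned to the central zone are $[-2m+j,2m+j-1]$. These partition the required sums. Each $M_i=|R_i|$ is at least $m/\eps$.

Set aside $b$ copies of $P$ for the blocks, $300$ for this step, and $700$ for Step 4. There remain $M_1+M_2+4m-k+O(1)$ shifts. Let $\Omega$ consist of any $M_1+M_2$ of them, and write $\mu(Q)=\sum_{p\in Q}(p-j+1)$. The definition of $A$ gives $|\mu(\Omega)-M_1|\le5m^2$. The average of $|p|$ over $\Omega$ is $O(\eps m)$.

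Sort $\Omega$ and take evenly spaced entries to split it into $\Omega_1,\Omega_2$ of sizes $M_1,M_2$. Each part gets its proportional share of $\sum p$ and $\sum|p|$, up to $O(m)$. While $\mu(\Omega_1)<M_1-6m^2$, we have $\mu(\Omega_2)>0$, so we can exchange a shift at most $j-1$ in $\Omega_1$ with a shift at least $j$ in $\Omega_2$. The total increase of $\mu(\Omega_1)$ is at most $M_1M_2/(M_1+M_2)$, and this also bounds the increase of $\sum|p-j+1|$ in either part. At the end, the two errors $|\Sigma\Omega_i-j_iM_i|$ add up to at most $17m^2$.

Now replace shifts of absolute value at most $m/10$ by shifts in $\pm[m/2,m]$ from the $300$ copies of $P$, until each error is at most $0.6m$. At most $50m$ replacements are needed. In each part, replace two more small shifts by two with the required sum. Then $\Sigma\Omega_i=j_iM_i$, and the average of $|p-j_i|$ over $\Omega_i$ is still $O(\eps m)$.

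Apply Lemma~\ref{lem:hall} to $\Omega_i$. Call the first and the last $4m$ labels of $R_i$, with their translates by $j_i$ as sums, its \emph{end zones}. By averaging, we can translate $\pi$ so that $O(\eps m)$ arcs cross the inner boundaries of these zones. Use every arc whose label or sum lies between the two zones. In each of the five zones, only $O(\eps m)$ labels and sums are now used, and equally many labels and sums are free.

\step{Step 4: completing the zones.}
The \emph{obstruction} of a free label $x$ is $\sum\nu(s-x)$, taken over the used sums $s$ of its zone. Define it symmetrically for a free sum. In the central zone all obstructions are at most $m/100$, by $(*)$. Here we use that $x+g(h)$ cannot be the sum on an edge at $h$ when $x$ is free. In an end zone, \eqref{eq:mix} shows that only $o(m)$ elements have obstruction above $m/200$. They lie within $2.1m$ of the inner boundary, so their arcs under $\pi$ join free elements of the zone. Use these arcs too. All remaining obstructions are now at most $m/100$.

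In each zone, split the free labels and the free sums, in increasing order, into ten nearly equal parts, with corresponding parts of equal size. Consider corresponding parts $X_0,S_0$. They have size $0.4m+O(\eps m)$ and lie in an interval of length $m$. Each $x\in X_0$ has $\sum_{s\in S_0}\nu(s-x)\ge m/3$, and symmetrically for $s\in S_0$.

Take a maximum matching between $X_0$ and $S_0$ using $14$ copies of $P$. Call a value $p$ of $P$ \emph{open} if it is used at most $10\nu(p)$ times. The other values have total multiplicity at most $m/20$ in $P$. Suppose that a label $x$ and a sum $s$ are unmatched. Open shifts join $x$ to at least $m/(4D)$ sums, all of them matched. Let $Q$ be the set of labels matched to these sums, and let $Q'$ be the set of sums not joined to $Q$ by an open shift. By \eqref{eq:mix},
\[
(1-\kappa)|Q||Q'|-o(m^2)\le|Q|m/20,
\]
so $|Q'|\le m/10$. Thus alternating walks from $x$ with two new triples reach all but $m/10$ sums, and these must all be matched. Likewise, such walks from $s$ reach all but $m/10$ labels. Some triple of the matching is reached from both sides. This gives an augmenting path with at most four new triples, all with open shifts. As $10\nu(p)+4\le14\nu(p)$, this contradicts maximality. Hence the $700$ copies of $P$ complete all five zones.

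\step{Step 5: the blocks.}
By balance, exactly $b(2m+1)$ shifts remain, and their average is $j-1$. They include the $b$ copies of $P$ set aside. Give one copy to each block, and deal out the other shifts cyclically in increasing order. Each block gets $2m+1$ shifts, with sum $(j-1)(2m+1)+O(m)$. Every element of $I$ is a difference of two values in $P$. Hence $O(1)$ exchanges with the last block can correct each sum exactly. These exchanges can use distinct shifts, since McDiarmid's inequality lets us assume in Step 1 that each nonzero difference has $\Omega(m)$ representations. Lemma~\ref{lem:exact}, with $X'=I$ and $S'=I+j-1$, gives a perfect matching for each block after translation. This completes the labeling.
\end{proof}

\subsection{Combining the Cases}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $\lambda$ from Lemma~\ref{lem:few} and $L$ from Lemma~\ref{lem:many}. Take $\delta\le1/20$ from Lemma~\ref{lem:parents}, applied with $\lambda/(20(L+2))$, and put $D=\lceil L/\delta\rceil$. Let $T$ have $k$ internal vertices, where $k$ is large. If a set $H$ below is empty, we delete nothing and use one internal vertex labeled $0$ as the anchor.

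Suppose first that at most $\lambda k/20$ vertices are adjacent to leaves. Apply Lemma~\ref{lem:prune} to $H=\{v:d(v)\ge5\}$. The smaller tree has at least $k$ vertices and at most $\lambda k$ leaves. Lemma~\ref{lem:few} gives it a standard labeling extending the anchor, and this extends to $T$.

Now suppose that more than $\lambda k/20$ vertices are adjacent to leaves. By Lemma~\ref{lem:many}, we may assume that $\sum_v\min\{d(v),D\}<Lk$. Then $H=\{v:d(v)\ge D\}$ has at most $\delta k$ vertices. Applying Lemma~\ref{lem:prune} to $H$ leaves a tree with between $k$ and $(L+2)k$ vertices, more than $\lambda k/20$ of which are adjacent to leaves. Lemma~\ref{lem:parents} gives it a standard labeling extending the anchor, and again this extends to $T$. In every case, $T$ is super edge-magic.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AAGH} A. Adamaszek, P. Allen, C. Grosu, and J. Hladk\'y, \emph{Almost all trees are almost graceful}, Random Structures Algorithms \textbf{56} (2020), 948--987.
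\bibitem{AG} S. Arumugam and K. A. Germina, \emph{On indexable graphs}, Discrete Math. \textbf{161} (1996), 285--289.
\bibitem{DK} T. Dai and T. Kelly, \emph{On the existence of reflecting $n$-queens configurations}, arXiv preprint, 2024.
\bibitem{ELNR} H. Enomoto, A. S. Llad\'o, T. Nakamigawa, and G. Ringel, \emph{Super edge-magic graphs}, SUT J. Math. \textbf{34} (1998), 105--109.
\bibitem{FIM} R. M. Figueroa-Centeno, R. Ichishima, and F. A. Muntaner-Batle, \emph{The place of super edge-magic labelings among other classes of labelings}, Discrete Math. \textbf{231} (2001), 153--168.
\bibitem{Gal} J. A. Gallian, \emph{A dynamic survey of graph labeling}, Electron. J. Combin., Dynamic Survey DS6.
\bibitem{GMS} S. Glock, D. Munh\'a Correia, and B. Sudakov, \emph{The $n$-queens completion problem}, Res. Math. Sci. \textbf{9} (2022), Paper 41.
\bibitem{GS} R. L. Graham and N. J. A. Sloane, \emph{On additive bases and harmonious graphs}, SIAM J. Algebraic Discrete Methods \textbf{1} (1980), 382--404.
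\bibitem{GW} O. Gross and R. Wagner, \emph{A continuous Colonel Blotto game}, RAND Research Memorandum RM-408, 1950.
\bibitem{Hall} M. Hall, Jr., \emph{A combinatorial problem on abelian groups}, Proc. Amer. Math. Soc. \textbf{3} (1952), 584--587.
\bibitem{Hov} M. Hovey, \emph{$A$-cordial graphs}, Discrete Math. \textbf{93} (1991), 183--194.
\bibitem{Kahn} J. Kahn, \emph{A linear programming perspective on the Frankl--R\"odl--Pippenger theorem}, Random Structures Algorithms \textbf{8} (1996), 149--157.
\bibitem{KR} A. Kotzig and A. Rosa, \emph{Magic valuations of finite graphs}, Canad. Math. Bull. \textbf{13} (1970), 451--461.
\bibitem{LPW} S. Letzter, A. Pokrovskiy, and E. Williams, \emph{On the gracesize of trees}, arXiv:2511.11331.
\bibitem{McD} C. McDiarmid, \emph{On the method of bounded differences}, Surveys in Combinatorics, Cambridge Univ. Press, 1989, 148--188.
\bibitem{Mon} R. Montgomery, \emph{Spanning trees in random graphs}, Adv. Math. \textbf{356} (2019), 106793.
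\bibitem{MPS} R. Montgomery, A. Pokrovskiy, and B. Sudakov, \emph{Embedding rainbow trees with applications to graph labelling and decomposition}, J. Eur. Math. Soc. \textbf{22} (2020), 3101--3132.
\bibitem{MP1} A. M\"uyesser and A. Pokrovskiy, \emph{A random Hall--Paige conjecture}, Invent. Math. \textbf{240} (2025).
\bibitem{MP2} A. M\"uyesser and A. Pokrovskiy, \emph{On the Graham--Sloane harmonious labelling conjecture}, arXiv:2509.05280.
\end{thebibliography}

\end{document}
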